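\documentclass[10pt,journal]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm,cite}
\usepackage{algorithm}
\usepackage{algpseudocode}

\renewcommand{\vec}[1]{\bm{#1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{define}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title{Hardness of Decoding Far Below Half the Minimum Distance via Failing Sets on Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that unique decoding of linear codes is NP-hard even when the number of errors is smaller than the minimum distance by a polynomial factor. Fix a finite field, a rate and a relative distance strictly below the Gilbert--Varshamov bound, and $\varepsilon>0$. Unless $\mathsf{NP}=\mathsf{RP}$, no polynomial-time algorithm corrects $N^{2/3+\varepsilon}$ errors in all length-$N$ linear codes with these parameters. The same holds for $d^{1/2+\varepsilon}$ errors in codes of minimum distance $d$, and for $N^{6/7+\varepsilon}$ errors in asymptotically good binary low-density parity-check codes. To our knowledge, NP-hardness was previously established only for a constant fraction of the minimum distance. The proof is a failure analysis of a specially designed measurement matrix, whose columns are indexed by points of an abelian surface. First, redundant rows are used to show that every small failing set lies on curves with many rational points. Next, we construct a surface on which these curves all have the least possible degree, although there are exponentially many of them. Finally, we add rows that remove all such curves except those that encode satisfying assignments of a given circuit.
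\end{abstract}

\section{Introduction}\label{sec:intro}

\IEEEPARstart{A}{linear} code of minimum distance $d$ determines every error pattern of weight less than $d/2$ from its syndrome. Finding that pattern is the \emph{bounded distance decoding} problem. It is the finite-field form of compressed sensing: a sparse signal is to be reconstructed from linear measurements that are guaranteed to identify it. Efficient decoders are known for many structured families, and it is natural to ask whether a large minimum distance alone makes it possible to correct a comparatively small number of errors.

Decoding with no guarantee on the distance was proved NP-hard by Berlekamp, McEliece, and van Tilborg \cite{BMT78}, and the complexity of the bounded distance problem was highlighted as an open question by Vardy \cite{Var97}. Dumer, Micciancio, and Sudan \cite{DMS03} proved hardness for $\alpha d$ errors for every $\alpha>1/2$, which is just outside the range of unique decoding. Recently, Kudria and Luo \cite{KL26} reached every constant $\alpha>0$. Both results use randomized reductions. Polynomial gaps are known for the nearest codeword problem, which carries no distance guarantee: the factor $N^{1/200}$ of \cite{OAI26}, where $N$ is the length, was improved to $N^{1-\varepsilon}$ by Song \cite{Song26}. Approximating the minimum distance itself is studied in \cite{DMS03,CW12,AK14,BGLR25} and in the very recent preprint \cite{SVP26}, whose full text we have not been able to consult. A gap for that problem does not by itself give hard instances of unique decoding, since a code with one light codeword may have many others of intermediate weight.

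In this work, we prove that bounded distance decoding stays NP-hard, under randomized reductions, when the ratio of the distance to the number of errors is $N^{1/3-\varepsilon}$. This holds over every fixed finite field, and for codes with any rate and relative distance strictly below the Gilbert--Varshamov bound. Thus, it is hard to correct $N^{2/3+\varepsilon}$ errors in such codes, and even to distinguish a word with that many errors from a word at linear distance from the code (Theorem~\ref{thm:good}). We also prove hardness for $d^{1/2+\varepsilon}$ errors (Theorem~\ref{thm:sqrt}) and for asymptotically good low-density parity-check (LDPC) codes (Corollary~\ref{cor:ldpc}).

Our approach has a parallel in the analysis of the interval-passing algorithm by Yakimenka and Rosnes \cite{YR18}. They treat failure as a property of the support of the signal, describe the failing supports, and eliminate small ones by means of redundant rows that have a single nonzero entry on the relevant set of positions. We study the failing sets of an optimal decoder, and we design the measurements so that the only small failing sets that survive are those that encode solutions of an NP-complete problem. No theorem of \cite{YR18} is needed in the proofs.

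Several other ingredients have precedents. Covering a set of positions by an interpolated curve is due to Sudan \cite{Sud97}. The principle that small dependent sets of points lie on curves of low degree appears in the work of Couvreur on dual algebraic geometry codes \cite{Cou12}, and of Bauer and Szemberg on complex abelian surfaces \cite{BS97}. Codes on abelian surfaces without curves of low genus are studied in \cite{ABHP19}, and gluing elliptic curves along torsion is classical \cite{FK91}. Our use of $p$-th powers is modeled on Stepanov's method \cite{Bom73}, and rank-one matrices encode quadratic equations as in \cite{BGLR25}.

Section~\ref{sec:notation} fixes notation and collects the results that we quote. Small failing sets on a general abelian surface are described in Section~\ref{sec:failing}, and Section~\ref{sec:surface} specializes to a surface with no curves of low degree. The rows that encode a circuit are added in Section~\ref{sec:rows}. The hardness results follow in Section~\ref{sec:hard}, and Section~\ref{sec:conclusion} concludes. The surface is constructed in the appendix.

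\section{Notation and Background}\label{sec:notation}
This section states the decoding problem and the facts on abelian surfaces that are used later.

\subsection{Notation}
Throughout, $\FF$ is a fixed finite field with $q_0$ elements and characteristic $p$, and $\FF_q$ is an extension of it with algebraic closure $K$. The $q_0$-ary entropy function is denoted by $H_{q_0}$, and Hamming distance by $\dist$. The zero code has infinite minimum distance. Implied constants may depend on $\FF$ and on all other parameters that are declared fixed.

\subsection{Bounded Distance Decoding}

\begin{define}\label{def:gap}
An instance of \emph{gap decoding} consists of a parity-check matrix of a linear code $\cC\subseteq\FF^N$, a word $\vec y\in\FF^N$, and numbers $t$ and $d$ with $2t\le d$. It is promised that the minimum distance of $\cC$ exceeds $d$, and that either $\dist(\vec y,\cC)\le t$ (a \emph{yes-instance}) or $\dist(\vec y,\cC)>d$ (a \emph{no-instance}). The task is to decide which case holds.
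\end{define}

A polynomial-time decoder for $t$ errors solves gap decoding, since we can run it with a time limit and check its output. We call a class of instances \emph{hard} if a bounded-error randomized polynomial-time algorithm for it implies $\mathsf{NP}=\mathsf{RP}$.

We use two results from complexity theory. First, $\mathsf{NP}\subseteq\mathsf{BPP}$ implies $\mathsf{NP}=\mathsf{RP}$ \cite{Ko82}. Second, there is a randomized polynomial-time map on Boolean circuits that sends unsatisfiable circuits to unsatisfiable circuits, and sends a satisfiable circuit with $m$ inputs to a circuit with exactly one satisfying input with probability $\Omega(1/m)$ \cite{VV86}.

\subsection{Abelian Surfaces}\label{sec:facts}
Let $A$ be an abelian surface over $\FF_q$, and let $\Theta$ be an ample effective divisor on $A$ defined over $\FF_q$. Put $D=\Theta^2$. A \emph{curve} is a reduced and irreducible closed curve on $A$ over $K$, possibly singular. Its \emph{degree} is $\Theta\cdot\Gamma$. For a divisor $B$ on $A$, let $L(B)$ be the $K$-space of rational functions $f$ with $\divi f+B\ge0$. If $B$ is defined over $\FF_q$, then $L(B)$ has a basis defined over $\FF_q$. For a Cartier divisor $B$ on a curve $\Gamma$, we regard $L_\Gamma(B)=H^0(\Gamma,\cO_\Gamma(B))$ as a space of rational functions on $\Gamma$.

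The following facts are standard.
\begin{itemize}
\item[(A1)] Any two effective divisors on $A$ have nonnegative intersection number, and the sum of an ample divisor and an effective divisor is ample. If $B$ is ample, then $H^1(A,\cO(B))=0$ and $\dim L(B)=B^2/2$ \cite[Secs.~6 and 16]{Mum70}.
\item[(A2)] The dualizing sheaf of a curve $\Gamma$ is $\omega_\Gamma=\cO_A(\Gamma)|_\Gamma$, so the arithmetic genus of $\Gamma$ is $\Gamma^2/2+1$. Every divisor $B$ satisfies the Hodge inequality $B^2\le(\Theta\cdot B)^2/D$ \cite[Secs.~III.7 and V.1]{Har77}.
\item[(A3)] An abelian surface over $\FF_q$ has at most $(\sqrt q+1)^4$ rational points \cite[Sec.~21]{Mum70}. For a curve $\Gamma$ defined over $\FF_q$, the Weil bound holds with the arithmetic genus \cite{AP96}, that is,
\[
\bigl|\,|\Gamma(\FF_q)|-q-1\bigr|\le(\Gamma^2+2)\sqrt q\,.
\]
\end{itemize}

\section{Failing Sets on Abelian Surfaces}\label{sec:failing}
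In this section, we define the measurements and show that their small failing sets are covered by curves, each of which contains many points of the set. We assume only that $D\ge4$ and that $s$ and $J$ are integers with $1\le s<J$.

\subsection{Measurements and Failing Sets}
Let $\cP\subseteq A(\FF_q)\setminus\Theta$ be a set of \emph{positions}. A \emph{signal} $T=(T_P)_{P\in\cP}$ assigns a matrix $T_P\in\FF_q^{n\times n}$ to each position. Its \emph{support} is the set of positions with $T_P\ne0$. We consider the equations
\begin{equation}\label{eq:global}
\sum_{P\in\cP}\varphi(P)\,T_P=0\qquad\text{for all }\varphi\in L(J\Theta)\,.
\end{equation}
The rows of the measurement matrix correspond to a spanning set of $L(J\Theta)$ defined over $\FF_q$. Every other function in $L(J\Theta)$ gives a redundant row.

\begin{define}
A \emph{failing set} is the support of a nonzero signal that satisfies \eqref{eq:global}.
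\end{define}

Two distinct signals have the same measurements only if they differ on a failing set. A row, redundant or not, cannot have exactly one nonzero entry on a failing set. The next lemma is our source of such rows.

\begin{lemma}\label{lem:isolate}
Let $B$ be a Cartier divisor on a curve $\Gamma$, and let $S$ be a finite, possibly empty, set of points of $\Gamma$ outside the support of $B$. If $\deg B>|S|+\Gamma^2$, then $H^1(\Gamma,\cO_\Gamma(B))=0$ and the evaluation map $L_\Gamma(B)\to K^S$ is onto.
\end{lemma}

\begin{IEEEproof}
Let $\mathcal F\subseteq\cO_\Gamma(B)$ be the subsheaf of sections that vanish on $S$. By the cohomology sequence of $0\to\mathcal F\to\cO_\Gamma(B)\to K^S\to0$, it suffices to prove $H^1(\mathcal F)=0$. Otherwise, Serre duality gives a nonzero map $\mathcal F\to\omega_\Gamma$. Both sheaves are torsion-free of rank one, so the map is injective with a cokernel of finite length. Hence $\chi(\mathcal F)\le\chi(\omega_\Gamma)$. By the Riemann--Roch theorem and (A2), this says that $\deg B-|S|\le\Gamma^2$, a contradiction.
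\end{IEEEproof}

Note that the points of $S$ may be singular points of $\Gamma$.

\subsection{Small-Size Failing Sets}
When a set $S$ is covered by a finite family of curves, we write $S_\Gamma$ for the set of points of $S$ that lie on the member $\Gamma$ and on no other member.

\begin{thm}\label{thm:cover}
Let $T$ be a nonzero signal that satisfies \eqref{eq:global}, with support $S$ of size at most $s^2$. Then $S$ is covered by a finite family of curves such that each member $\Gamma$, of degree $\delta$ say, has the following properties.
\begin{enumerate}
\item $|S_\Gamma|\ge(J-s)\delta$. In particular, $\Gamma\not\subseteq\Theta$.
\item There is a Cartier divisor $B$ on $\Gamma$, supported outside $S_\Gamma$, with $\deg B\ge(J-s)\delta+\Gamma^2$ and
\begin{equation}\label{eq:oncurve}
\sum_{P\in S_\Gamma}\varphi(P)\,T_P=0\qquad\text{for all }\varphi\in L_\Gamma(B)\,.
\end{equation}
\end{enumerate}
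\end{thm}

\begin{IEEEproof}
Since $\dim L(s\Theta)=s^2D/2>|S|$, some nonzero $f\in L(s\Theta)$ vanishes on $S$. The effective divisor $Z_0=\divi f+s\Theta$ then contains $S$. Choose a minimal family of its components that covers $S$, and let $Z\le Z_0$ be their sum, each taken once. Fix a member $\Gamma$ and put $Z'=Z-\Gamma$. By minimality $S_\Gamma\ne\varnothing$, so $\Gamma\not\subseteq\Theta$.

Let $B$ be the restriction of $J\Theta-Z'$ to $\Gamma$. Its support lies in $\Theta\cup Z'$ and therefore avoids $S_\Gamma$. The divisor $J\Theta-Z$ is linearly equivalent to $(J-s)\Theta+(Z_0-Z)$. By (A1), it is ample and
\[
\deg B=(J\Theta-Z)\cdot\Gamma+\Gamma^2\ge(J-s)\delta+\Gamma^2\,.
\]
Moreover, $H^1(A,\cO(J\Theta-Z))=0$, so the restriction map $L(J\Theta-Z')\to L_\Gamma(B)$ is onto. A function in $L(J\Theta-Z')$ belongs to $L(J\Theta)$ and vanishes on $S\setminus S_\Gamma$, because these points lie on $Z'$ and off $\Theta$. Thus, \eqref{eq:oncurve} follows from \eqref{eq:global}.

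Suppose that $|S_\Gamma|<(J-s)\delta$. By Lemma~\ref{lem:isolate}, some $\varphi\in L_\Gamma(B)$ is nonzero at exactly one point $P\in S_\Gamma$. Then \eqref{eq:oncurve} gives $T_P=0$, although $P\in S$. This proves the first property.
\end{IEEEproof}

\section{Measurement Matrices From Glued Elliptic Curves}\label{sec:surface}
The number of points required by Theorem~\ref{thm:cover} is proportional to the degree of the curve, whereas a curve of moderate degree has at most about $q$ rational points. We exploit this by choosing $J$ so that only the curves of least degree have enough points. To encode a hard problem, we need exponentially many such curves.

\begin{example}
Take the plane in place of $A$, with the polynomials of degree at most $J$ as rows. The curves of least degree are the lines, and any $J+2$ collinear positions form a failing set. There are only $O(q^2)$ lines over $\FF_q$, so they can be searched exhaustively.
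\end{example}

\subsection{A Surface With No Curves of Low Degree}
Fix an integer $h\ge8$, and let $n$ be sufficiently large. Put $D=2(n+1)$, let $\ell+1$ be the least power of $q_0$ that exceeds $D+1$, and set
\begin{equation}\label{eq:params}
\begin{aligned}
r&=(\ell+1)^h\,, & q&=r^2\,,\\
s&=\lfloor r/(5pD^2)\rfloor\,, & J&=4pDs\,.
\end{aligned}
\end{equation}
Then $D^h\le r=O(n^h)$, $s=\Omega(r/n^2)$, and $(J+s)D\le r$.

\begin{thm}\label{thm:surface}
There are an abelian surface $A$ and an ample effective divisor $\Theta$, both defined over $\FF_q$, with $\Theta^2=D$ and the following properties.
\begin{enumerate}
\item Every curve on $A$ has degree at least $D$.
\item At most $q^{\delta^2}$ curves of degree $\delta$ are defined over $\FF_q$.
\item In time polynomial in $n$, one can list $A(\FF_q)\setminus\Theta$ and evaluate on it a basis $1,x_0,\dotsc,x_{n-1}$ of $L(\Theta)$ and a spanning set of $L(J\Theta)$, both defined over $\FF_q$.
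\end{enumerate}
\end{thm}

\begin{IEEEproof}
The proof is deferred to the appendix.
\end{IEEEproof}

We use this surface from now on. By the first property, an effective divisor $B$ with $\Theta\cdot B=D$ is a single curve. In particular, $\Theta$ is a curve, and so is
\[
\Gamma_{\vec v}=\divi\Bigl(\sum_{i=0}^{n-1}v_ix_i\Bigr)+\Theta
\]
for every nonzero $\vec v\in K^n$. Functions with the same divisor are proportional. Hence $\Gamma_{\vec v}\ne\Theta$, and $\Gamma_{\vec v}$ determines $\vec v$ up to a scalar.

\subsection{Choice of the Positions}
To keep the code short, we use only a random sample of the rational points.

\begin{define}\label{def:balanced}
A set $\cP\subseteq A(\FF_q)\setminus\Theta$ is \emph{balanced} if $|\cP|\le2r^3$ and
\begin{itemize}
\item[(B1)] $|\Gamma\cap\cP|\le JD+s\delta$ for every curve $\Gamma$ of degree $\delta\le s/D$;
\item[(B2)] $|\Gamma\cap\cP|\ge JD$ for every curve $\Gamma\ne\Theta$ of degree $D$ that is defined over $\FF_q$.
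\end{itemize}
\end{define}

\begin{lemma}\label{lem:balanced}
Put $k=JD+sD/2$, and include each point of $A(\FF_q)\setminus\Theta$ in $\cP$ independently with probability $k/q$. Then $\cP$ is balanced with probability $1-e^{-\Omega(n)}$.
\end{lemma}

\begin{IEEEproof}
We use the Chernoff bound in the following form: a sum of independent indicators with mean $\mu$ deviates from $\mu$ by at least $u$ with probability at most $2\exp(-u^2/(2\mu+u))$. Since $k\le r$, the sampling probability is at most $1/r$. By (A3), the mean of $|\cP|$ is at most $(r+1)^4/r$, so $|\cP|>2r^3$ has probability $e^{-\Omega(r^3)}$.

Let $\Gamma\ne\Theta$ be a curve of degree $\delta\le s/D$. If $\Gamma$ is not defined over $\FF_q$, then its rational points also lie on its Frobenius conjugate $\Gamma'\ne\Gamma$, which has the same degree. By (A1) and (A2), their number is at most
\[
\Gamma\cdot\Gamma'\le(\Gamma+\Gamma')^2/2\le2\delta^2/D\le s\delta\,,
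\]
so (B1) holds for $\Gamma$.

Now let $\Gamma$ be defined over $\FF_q$. At most $\delta$ of its points lie on $\Theta$. By (A2) and (A3), the number of its rational points off $\Theta$ differs from $q$ by at most $(\delta^2/D+2)r+1+\delta\le\delta^2r$. Put $u=s\delta/4$. The mean $\mu$ of $|\Gamma\cap\cP|$ then satisfies $|\mu-k|\le\delta^2\le u$, and in particular $\mu\le r+u$. Therefore,
\[
\frac{u^2}{2\mu+u}\ge\min\Bigl\{\frac{u^2}{4r},\frac u6\Bigr\}
\ge\delta^2\min\Bigl\{\frac{s^2}{64r},\frac D{24}\Bigr\}=\frac{D\delta^2}{24}
\]
for large $n$. By Theorem~\ref{thm:surface}, the probability that some such curve has $\bigl||\Gamma\cap\cP|-k\bigr|>s\delta/2$ is at most
\[
\sum_{\delta\ge D}2q^{\delta^2}e^{-D\delta^2/24}=e^{-\Omega(n)}\,,
\]
because $\ln q=O(\log n)$. Outside this event, (B1) holds since $\delta\ge D$, and (B2) holds since $D\le s/D$ and $k-sD/2=JD$.
\end{IEEEproof}

\begin{cor}\label{cor:minimal}
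If $\cP$ is balanced, then every curve $\Gamma$ in the family of Theorem~\ref{thm:cover} has degree $D$ and satisfies $|S_\Gamma|\le(J+s)D$.
\end{cor}

\begin{IEEEproof}
From $(J-s)\delta\le|S_\Gamma|\le s^2$ we get $\delta\le s/D$. Hence (B1) applies and gives $(J-2s)\delta\le JD$. Since $J>2s(D+1)$, this excludes $\delta\ge D+1$. Thus $\delta=D$, and the bound on $|S_\Gamma|$ is (B1).
\end{IEEEproof}

\section{Adding Rows That Encode a Circuit}\label{sec:rows}
At this point, every curve $\Gamma_{\vec v}$ defined over $\FF_q$ may carry a small failing set. In this section, we add two kinds of rows, each involving a single position, which remove the unwanted ones. We assume throughout that $\cP$ is balanced.

\subsection{Rows That Force Rank One}
Let $\rho$ be the power of $p$ with $2sD<\rho\le2psD$, so that $\rho<J-s$. For a point $P\notin\Theta$, let $\vec x^\rho(P)$ be the column vector with entries $x_0(P)^\rho,\dotsc,x_{n-1}(P)^\rho$. We add the linear equations
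\begin{equation}\label{eq:frob}
T_P\,\vec x^\rho(P)=\vec0\qquad\text{for all }P\in\cP\,.
\end{equation}
These put only one vector in the kernel of each $T_P$. The next lemma shows that, on a small failing set, the kernel must contain the corresponding vectors for a whole curve.

\begin{lemma}\label{lem:rank}
In the setting of Theorem~\ref{thm:cover}, assume that $T$ also satisfies \eqref{eq:frob}. Let $\Gamma$ be a member of the family and let $P\in S_\Gamma$. Then $\Gamma=\Gamma_{\vec v}$ whenever $(v_0^\rho,\dotsc,v_{n-1}^\rho)$ is a nonzero row of $T_P$. In particular, $T_P$ has rank one.
\end{lemma}

\begin{IEEEproof}
Let $B$ be the divisor from Theorem~\ref{thm:cover}, and let $\theta$ be the restriction of $\Theta$ to $\Gamma$. By Corollary~\ref{cor:minimal}, $\theta$ is an effective Cartier divisor of degree $D$. Take any smooth point $Q\in\Gamma(K)$ outside $\Theta\cup S_\Gamma$, and put $\vec w_P=T_P\,\vec x^\rho(Q)$ for $P\in S_\Gamma$. We claim that
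\begin{equation}\label{eq:extra}
\sum_{P\in S_\Gamma}\varphi(P)\,\vec w_P=\vec0
\end{equation}
for all $\varphi\in L_\Gamma(B+\rho Q)$.

First, \eqref{eq:extra} holds for $\varphi\in L_\Gamma(B)$, by \eqref{eq:oncurve}.

Second, let $\varphi\in L_\Gamma(B-\rho\theta+\rho Q)$, and write $T_P^{(i)}$ for the $i$-th column of $T_P$. Since $\rho$ is a power of the characteristic, \eqref{eq:frob} gives
\[
\vec w_P=\sum_{i=0}^{n-1}\bigl(x_i(Q)-x_i(P)\bigr)^\rho\,T_P^{(i)}\,.
\]
The restriction of $x_i(Q)-x_i$ to $\Gamma$ lies in $L_\Gamma(\theta-Q)$. Hence $\varphi\cdot(x_i(Q)-x_i)^\rho\in L_\Gamma(B)$. Applying \eqref{eq:oncurve} to this function, taking the $i$-th column, and summing over $i$, we obtain \eqref{eq:extra} for $\varphi$.

Since $Q$ is outside the support of $\theta$, the sequence
\begin{multline*}
0\to\cO_\Gamma(B-\rho\theta)\to\cO_\Gamma(B)\oplus\cO_\Gamma(B-\rho\theta+\rho Q)\\
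\to\cO_\Gamma(B+\rho Q)\to0
\end{multline*}
is exact, where the last map is addition. We have
\[
\deg(B-\rho\theta)\ge(J-s-\rho)D+\Gamma^2>\Gamma^2\,,
\]
so the first sheaf has no $H^1$ by Lemma~\ref{lem:isolate}. Thus, $L_\Gamma(B+\rho Q)$ is the sum of the two spaces treated above, and the claim follows.

By the choice of $\rho$ and Corollary~\ref{cor:minimal},
\begin{align*}
\deg(B+\rho Q)&\ge(J-s)D+\rho+\Gamma^2\\
&>(J+s)D+\Gamma^2\ge|S_\Gamma|+\Gamma^2\,.
\end{align*}
So, for each $P\in S_\Gamma$, Lemma~\ref{lem:isolate} provides a function $\varphi\in L_\Gamma(B+\rho Q)$ whose only nonzero value on $S_\Gamma$ is at $P$. From \eqref{eq:extra} we conclude that $\vec w_P=\vec0$.

If $(v_0^\rho,\dotsc,v_{n-1}^\rho)$ is a nonzero row of $T_P$, this means that $(\sum_iv_ix_i(Q))^\rho=0$, that is, $Q\in\Gamma_{\vec v}$. There are infinitely many choices of $Q$, so $\Gamma=\Gamma_{\vec v}$. As $\Gamma$ determines $\vec v$ up to a scalar, all nonzero rows of $T_P$ are proportional.
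\end{IEEEproof}

\subsection{Rows That Check the Circuit}
Consider a circuit of NAND gates whose wires, including the inputs, are numbered $1,\dotsc,n-1$, the last being the output. A \emph{solution} is a vector $\vec z\in\{0,1\}^n$ with $z_0=1$ whose other entries are the wire values on a satisfying input. Let $\cM$ be the space of symmetric matrices $M\in\FF_q^{n\times n}$ such that
\begin{itemize}
\item $M_{ii}=M_{0i}$ for all $i$;
\item $M_{0m}=M_{00}-M_{ij}$ for every gate with inputs $i,j$ and output $m$;
\item $M_{0,n-1}=M_{00}$.
\end{itemize}
The rank-one matrices in $\cM$ are exactly the nonzero multiples of $\vec z\vec z^{\mathsf T}$, where $\vec z$ is a solution. Indeed, a symmetric matrix of rank one has the form $\lambda\vec z\vec z^{\mathsf T}$. The first condition reads $z_i^2=z_0z_i$, so $z_0\ne0$, and after scaling to $z_0=1$ all entries are in $\{0,1\}$. The other conditions read $z_m=1-z_iz_j$ and $z_{n-1}=1$.

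Our last equations are
\begin{equation}\label{eq:local}
T_P\in\cM\qquad\text{for all }P\in\cP\,.
\end{equation}
Call a signal \emph{admissible} if it is nonzero and satisfies \eqref{eq:global}, \eqref{eq:frob}, and \eqref{eq:local}.

\begin{thm}\label{thm:structure}
Let $\cP$ be balanced.
\begin{enumerate}
\item For each solution $\vec z$, the set $\Gamma_{\vec z}\cap\cP$ has at most $r$ elements and contains the support of an admissible signal.
\item If the support of an admissible signal has at most $s^2$ elements, then it lies in the union of the curves $\Gamma_{\vec z}$ over all solutions $\vec z$.
\end{enumerate}
\end{thm}

\begin{IEEEproof}
Let $\vec z$ be a solution and put $f=\sum_iz_ix_i$. By (B1) and (B2),
\[
JD\le|\Gamma_{\vec z}\cap\cP|\le(J+s)D\le r\,.
\]
The subspace $f\cdot L((J-1)\Theta)$ of $L(J\Theta)$ vanishes on $\Gamma_{\vec z}\cap\cP$. Hence the corresponding columns of the measurement matrix have rank at most
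\[
J^2D/2-(J-1)^2D/2=JD-D/2\,.
\]
They therefore satisfy a nontrivial linear relation, with coefficients $c_P\in\FF_q$. Put $T_P=c_P\vec z\vec z^{\mathsf T}$ on $\Gamma_{\vec z}\cap\cP$ and $T_P=0$ elsewhere. This signal satisfies \eqref{eq:global} and \eqref{eq:local}. It satisfies \eqref{eq:frob} because $\vec z^{\mathsf T}\vec x^\rho(P)=f(P)^\rho=0$ on $\Gamma_{\vec z}\cap\cP$.

For the second statement, cover the support as in Theorem~\ref{thm:cover}. Let $\Gamma$ be a member of the family and pick $P\in S_\Gamma$. By Lemma~\ref{lem:rank} and \eqref{eq:local}, $T_P=\lambda\vec z\vec z^{\mathsf T}$ for a solution $\vec z$ and some $\lambda\ne0$. Row $0$ of this matrix is the entrywise $\rho$-th power of $\lambda^{1/\rho}\vec z$. Lemma~\ref{lem:rank} now gives $\Gamma=\Gamma_{\vec z}$.
\end{IEEEproof}

Theorem~\ref{thm:structure} describes the small supports for satisfiable circuits as well as for unsatisfiable ones. In particular, if the solution is unique, then no admissible signal has a support of size greater than $r$ and at most $s^2$. This is the property that unique decoding requires.

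\section{Hardness Results}\label{sec:hard}
We now turn Theorem~\ref{thm:structure} into a reduction, first for general codes and then for asymptotically good ones. Fix $0<\varepsilon<1/3$, and take $h=\lceil5/\varepsilon\rceil$ in \eqref{eq:params}.

\subsection{General Linear Codes}
Expand each entry of a signal in a basis of $\FF_q$ over $\FF$. Each position becomes a block of $\beta=n^2\log_{q_0}q$ symbols, and the signals that satisfy \eqref{eq:global}, \eqref{eq:frob}, and \eqref{eq:local} form a linear code $\cC$ over $\FF$. Its length is $N_0=\beta|\cP|$. For balanced $\cP$, we have
\begin{equation}\label{eq:sizes}
\begin{gathered}
N_0=O(r^3n^2\log n)\,,\\
t_0\triangleq\beta r=O(rn^2\log n)\,,\qquad d_0\triangleq s^2=\Omega(r^2/n^4)\,.
\end{gathered}
\end{equation}
Let $\cC_j$ be the subcode of $\cC$ on which the first $j$ coordinates vanish. The instances are produced by Algorithm~\ref{alg:red}, which runs in polynomial time by Theorem~\ref{thm:surface}.

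\begin{algorithm}[t]
\caption{Decoding Instances From a Circuit}\label{alg:red}
\begin{algorithmic}[1]
\State Sample $\cP$ as in Lemma~\ref{lem:balanced}
\State Compute $\cC$ from \eqref{eq:global}, \eqref{eq:frob}, and \eqref{eq:local}
\For{$j=1,\dotsc,N_0$}
\If{some codeword starts with $j-1$ zeros and a one}
\State Let $\vec y_j$ be any such codeword of $\cC$
\State Output the instance $(\cC_j,\vec y_j,t_0,d_0)$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:instances}
Let $\cP$ be balanced. If the circuit has no solution, then $\cC$ has minimum distance greater than $d_0$ and every output of Algorithm~\ref{alg:red} is a no-instance. If it has exactly one solution, then some output is a yes-instance.
\end{lemma}

\begin{IEEEproof}
By \eqref{eq:sizes}, $2t_0\le d_0$ for large $n$. Call a nonzero codeword of $\cC$ \emph{light} if its weight is at most $d_0$. A light codeword is an admissible signal supported on at most $s^2$ positions.

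If there is no solution, then by Theorem~\ref{thm:structure} there is no light codeword. Thus $\cC_j$ has minimum distance greater than $d_0$, and $\dist(\vec y_j,\cC_j)>d_0$ because $\vec y_j\in\cC\setminus\cC_j$.

If there is exactly one solution, then by Theorem~\ref{thm:structure} light codewords exist, and all of them have weight at most $t_0$. Choose a light codeword $\vec e$ whose first nonzero coordinate $j$ is as large as possible, and scale it so that $e_j=1$. Then $\cC_j$ contains no light codeword, so its minimum distance exceeds $d_0$. Finally, $\vec y_j-\vec e\in\cC_j$, so $\dist(\vec y_j,\cC_j)\le t_0$.
\end{IEEEproof}

\begin{thm}\label{thm:sqrt}
Over every fixed finite field and for every fixed $0<\varepsilon<1/3$, gap decoding is hard on instances with $t\le d^{1/2+\varepsilon}$.
\end{thm}

\begin{IEEEproof}
For large $n$ we have $s^2\ge r$, and hence
\[
d_0^{1/2+\varepsilon}\ge s\,r^\varepsilon\ge s\,n^5\ge t_0\,.
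\]
Suppose that there is an algorithm for such instances, and reduce its error probability to $2^{-n}$ by repetition. Given a circuit, apply the map of \cite{VV86}. Pad the result with dummy gates to $n-1$ wires, where $n$ is a sufficiently large fixed polynomial in the size of the original circuit. Run Algorithm~\ref{alg:red}, and accept if the assumed algorithm accepts at least one output within its time bound.

By Lemmas~\ref{lem:balanced} and \ref{lem:instances}, an unsatisfiable circuit is accepted with probability $e^{-\Omega(n)}$, and a satisfiable one with probability $\Omega(1/n)$. In the second case some outputs may violate the promise, but the answers on them cannot prevent acceptance. Repeating the procedure $O(n)$ times gives $\mathsf{NP}\subseteq\mathsf{BPP}$.
\end{IEEEproof}

\subsection{Codes Near the Gilbert--Varshamov Bound}
To obtain linear distance, we apply a sparse random linear map, in the manner of \cite{KOR00}. To obtain constant rate, we add a random code.

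\begin{thm}\label{thm:good}
Fix $0<\varepsilon<1/3$, $0<\eta<1-1/q_0$, and $0<R<1-H_{q_0}(\eta)$. Gap decoding is hard for codes of length $N$ and rate at least $R$, with
\[
d=\eta N\qquad\text{and}\qquad t=N^{2/3+\varepsilon}\,.
\]
In particular, unless $\mathsf{NP}=\mathsf{RP}$, no polynomial-time algorithm corrects $N^{2/3+\varepsilon}$ errors in all sufficiently long linear codes of rate at least $R$ and relative distance at least $\eta$.
\end{thm}

\begin{IEEEproof}
Put $N=r^3n^3$ and $\kappa=(\ln N)/d_0$. We may assume that $\cP$ is balanced, so that $N_0=o(N)$. Let $\Phi$ be an $N\times N_0$ matrix with independent entries, each of which is chosen uniformly from $\FF$ with probability $\kappa$ and is set to zero otherwise. Let $\Psi$ be an independent uniformly random $N\times\lceil RN\rceil$ matrix. We replace each output of Algorithm~\ref{alg:red} by the code and the word
\[
\cC_j'=\{\Phi\vec c+\Psi\vec m:\vec c\in\cC_j,\ \vec m\in\FF^{\lceil RN\rceil}\}\,,\quad\vec y_j'=\Phi\vec y_j\,.
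\]

Let $\cC^*\subseteq\FF^{N_0}$ be any linear code of minimum distance greater than $d_0$, chosen independently of $\Phi$ and $\Psi$. We claim that, with probability $1-e^{-\Omega(N)}$, the vector $\Phi\vec c+\Psi\vec m$ has weight greater than $\eta N$ for all nonzero pairs $(\vec c,\vec m)$ with $\vec c\in\cC^*$.

If $\vec m\ne\vec0$, this vector is uniform. If $\vec m=\vec0$, its coordinates are independent. Each of them is uniform when conditioned on an event of probability at least $1-(1-\kappa)^{d_0}\ge1-1/N$, namely that its row of $\Phi$ has a uniformly chosen entry in the support of $\vec c$. In both cases, each value of the vector has probability at most
\[
(1/q_0+1/N)^N\le e^{q_0}q_0^{-N}\,.
\]
At most $q_0^{H_{q_0}(\eta)N}$ vectors have weight at most $\eta N$. The claim therefore fails with probability at most
\[
e^{q_0}\,q_0^{\,N_0+\lceil RN\rceil-(1-H_{q_0}(\eta))N}=e^{-\Omega(N)}\,.
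\]

If the circuit has no solution, apply the claim to $\cC^*=\cC$. Every $\cC'_j$ then has rate at least $R$ and minimum distance greater than $\eta N$. Also $\dist(\vec y_j',\cC_j')>\eta N$, because $\vec y_j\in\cC\setminus\cC_j$.

If the circuit has exactly one solution, take $j$ and $\vec e$ from the proof of Lemma~\ref{lem:instances}, and apply the claim to $\cC^*=\cC_j$. The code $\cC_j'$ has the required rate and distance, and $\vec y_j'-\Phi\vec e\in\cC_j'$. By \eqref{eq:sizes}, the expected weight of $\Phi\vec e$ is at most
\[
N\kappa t_0=O(r^2n^9\log^2n)\,,
\]
whereas $N^{2/3+\varepsilon}\ge r^2r^{3\varepsilon}\ge r^2n^{15}$. By Markov's inequality, we obtain a yes-instance with probability $1-o(1)$. The proof is completed as for Theorem~\ref{thm:sqrt}.
\end{IEEEproof}

\subsection{Low-Density Parity-Check Codes}
A sparse parity-check matrix does not remove the difficulty.

\begin{cor}\label{cor:ldpc}
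Fix $0<\varepsilon<1/7$. Gap decoding is hard for binary codes of length $N'$ and rate at least $1/4$ that are given by a parity-check matrix with column weights at most $3$ and row weights at most $6$, with $d=N'/100$ and $t=(N')^{6/7+\varepsilon}$.
\end{cor}

\begin{IEEEproof}
Start from a binary instance of Theorem~\ref{thm:good} with $\eta=1/4$ and $R=1/10$, given by at most $N$ parity checks. Replace each coordinate by $m=\lceil N^{4/3}\rceil$ copies, joined in a chain by equality checks. Apply the $i$-th original check to the $i$-th copies, and break it into checks of weight at most $3$ by introducing its partial sums as new coordinates. All column weights are now at most $3$, and the length $N_1$ satisfies $Nm\le N_1\le Nm+N^2\le2Nm$.

Forming copies and partial sums is a linear map on all of $\FF_2^N$, and it takes the old code onto the new one. It sends a word of weight $w$ to a word of weight between $mw$ and $mw+N^2$. We apply it to the received word as well.

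Next, take the direct sum with a random code from Gallager's $(3,6)$-regular ensemble, of length $N_2\in[N_1,N_1+5]$, and extend the received word by zeros. That code has rate at least $1/2$, and its minimum distance exceeds $N_2/50$ with probability $1-o(1)$ \cite[Ch.~2]{Gal63}. With $N'=N_1+N_2$, the direct sum has rate at least $1/4$ and minimum distance greater than $\min\{Nm/4,N_2/50\}\ge N'/100$.

In a no-instance, the received word is at distance greater than $Nm/4\ge N'/100$ from the code. In a yes-instance, the distance is at most $mN^{2/3+\varepsilon}+N^2=O(N^{2+\varepsilon})$. Since $N'\ge N^{7/3}$, this is below $(N')^{6/7+\varepsilon}$ for large $N$.
\end{IEEEproof}

\section{Conclusion}\label{sec:conclusion}
We have shown that unique decoding remains NP-hard, under randomized reductions, when the number of errors is polynomially smaller than the minimum distance. This holds even for codes close to the Gilbert--Varshamov bound and for asymptotically good LDPC codes. The proof locates every small failing set of a measurement matrix on an abelian surface.

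We do not claim that the exponent $2/3$ is optimal. In a code of constant relative distance, $O(\log N)$ errors can be corrected in polynomial time by repeatedly erasing a random set of positions, and the range between $\log N$ and $N^{2/3}$ is not settled here. Nor does the argument cover Euclidean lattices, since the coefficients $c_P$ in the proof of Theorem~\ref{thm:structure} are arbitrary field elements.

\section*{Appendix\\Proof of Theorem~\ref{thm:surface}}

We need two groups of known results. The first concerns elliptic curves over $\FF_q$, where $q=r^2$. There is a curve with trace of Frobenius $2r$ \cite[Thm.~4.1]{Wat69}. If $|\tau|\le2r$, $p\nmid\tau$, $\ell\mid q-1$, and $\ell^2\mid q+1-\tau$, then there is a curve of trace $\tau$ whose group of rational points contains $(\ZZ/\ell\ZZ)^2$ \cite{Ruc87}.

The second is from \cite[Sec.~23]{Mum70}. For a line bundle $\mathcal L$ on an abelian variety over $K$, let $\mathcal K(\mathcal L)$ be the group of points whose translations preserve $\mathcal L$. It carries an alternating pairing $e^{\mathcal L}$, which depends only on the algebraic equivalence class of $\mathcal L$, is multiplicative in $\mathcal L$, and is compatible with pullback by homomorphisms. The bundle descends to the quotient by a finite subgroup $G$ if and only if $G\subseteq\mathcal K(\mathcal L)$ and $e^{\mathcal L}$ is trivial on $G$. On an elliptic curve $E$, a bundle of degree $m$ has $\mathcal K(\mathcal L)=E[m]$, and for $m=\ell$ the pairing is the Weil pairing, up to a fixed sign convention.

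{\flushleft\emph{Construction.}}

Note that $p\nmid\ell$, $\ell>D$, and $\ell\mid r-1$. Let $E$ have trace $2r$. Its Frobenius endomorphism is multiplication by $r$, so $E(\FF_q)=E[r-1]\supseteq E[\ell]$. The trace $\tau=2r-\ell^2$ meets the conditions above, since $\ell^2\le r$ and $q+1-\tau=(r-1)^2+\ell^2$. Let $E'$ be a curve of this trace with $E'[\ell]\subseteq E'(\FF_q)$.

The curve $E$ is supersingular and $E'$ is ordinary, so there is no nonzero homomorphism between them over $K$. Consequently, every line bundle on $X=E\times E'$ is the external product of a bundle on $E$ and a bundle on $E'$. We call the pair of their degrees its \emph{bidegree}.

Choose bases $P_1,P_2$ of $E[\ell]$ and $P_1',P_2'$ of $E'[\ell]$ whose Weil pairings equal the same primitive $\ell$-th root of unity $\zeta$. Put $a=n+1=D/2$, and let $G\subseteq X(\FF_q)$ be generated by
\[
g_1=(P_1,P_1')\qquad\text{and}\qquad g_2=(P_2,-aP_2')\,.
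\]
Then $|G|=\ell^2$. Define $A=X/G$, and let $\pi:X\to A$ be the quotient map, which is an \'etale isogeny over $\FF_q$.

\begin{lemma}\label{lem:descent}
A line bundle on $X$ over $K$ is a pullback from $A$ if and only if its bidegree is $(\ell u,\ell v)$ for integers $u,v$ with $u\equiv av\pmod\ell$.
\end{lemma}

\begin{IEEEproof}
Both components of $g_1$ have order $\ell$, and $\ell G=0$. Hence $G\subseteq\mathcal K(\mathcal L)$ if and only if the bidegree of $\mathcal L$ has the form $(\ell u,\ell v)$. In that case $e^{\mathcal L}(g_1,g_2)=\zeta^{\pm(u-av)}$, and the descent criterion gives the result.
\end{IEEEproof}

We say that a divisor or line bundle on $A$ has \emph{type} $(u,v)$ if its pullback has bidegree $(\ell u,\ell v)$. Since $\deg\pi=\ell^2$, divisors of types $(u,v)$ and $(u',v')$ have intersection number $uv'+u'v$. Divisors of the same type are thus numerically equivalent, and hence, on an abelian variety, they differ by an element of $\Pic^0(A)$.

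By Lemma~\ref{lem:descent}, there is a bundle $\mathcal L$ of type $(a,1)$ over $K$. Its Frobenius conjugate $\mathcal L^\sigma$ has the same type. By Lang's theorem \cite{Lan56}, the map $\mathcal N\mapsto\mathcal N^\sigma\otimes\mathcal N^{-1}$ is onto on $\Pic^0(A)$. After twisting $\mathcal L$ by a suitable element of $\Pic^0(A)$, we may therefore assume that its class is fixed by $\sigma$. Since $A$ has a rational point, $\mathcal L$ is then defined over $\FF_q$. It is ample because its pullback is, and so it has a nonzero section. This gives an effective divisor of type $(a,1)$ over $\FF_q$. Let $\Theta$ be any such divisor. Then $\Theta$ is ample, $\Theta^2=2a=D$, and $\dim L(\Theta)=n+1$.

{\flushleft\emph{Degrees of Curves.}}

Let $\Gamma$ be a curve of type $(u,v)$. Its pullback is effective and nonzero, so $u,v\ge0$ and $(u,v)\ne(0,0)$. Its degree is $u+av$, and $u\equiv av\pmod\ell$ by Lemma~\ref{lem:descent}. There are three cases.
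\begin{itemize}
\item If $v=0$, then $u\ge\ell>D$.
\item If $v=1$, then $u\ge a$ because $a<\ell$, so $u+av\ge D$.
\item If $v\ge2$, then $av\ge D$.
\end{itemize}
This proves the first property.

{\flushleft\emph{Number of Curves.}}

Let $\delta\ge D\ge4$. A curve $\Gamma$ of degree $\delta$ has one of at most $\delta/a+1\le\delta$ types. By (A3), applied to $\Pic^0(A)$, the divisors over $\FF_q$ of a given type fall into at most $(r+1)^4\le q^3$ linear equivalence classes. By (A1) and (A2),
\[
\dim L(\Gamma)\le\dim L(\Gamma+\Theta)\le\frac{(\delta+D)^2}{2D}\le\frac{\delta^2}2\,.
\]
So the number of curves of degree $\delta$ over $\FF_q$ is at most $\delta q^{3+\delta^2/2}\le q^{\delta^2}$. This proves the second property.

{\flushleft\emph{Computation.}}

The numbers $q$, $\ell$, and $J$ are polynomial in $n$. We find $E$, $E'$, and the torsion bases by exhaustive search. Weil pairings \cite{Mil04} and Riemann--Roch spaces on elliptic curves \cite{Hes02} can be computed in time polynomial in $q$ and the sizes of the divisors involved. In fixed characteristic, one can also construct $\FF_{q^\ell}$ and find roots of polynomials over it in polynomial time \cite{Sho90,Ber70}.

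We first find $\Theta$. For $(Y,Y')\in X(\FF_q)$, put
\[
\Delta_1=(\ell a-1)(O)+(Y)\,,\qquad\Delta_2=(\ell-1)(O')+(Y')\,,
\]
where $O$ and $O'$ are the origins, and let $\Delta=\Delta_1\times E'+E\times\Delta_2$. The space $L_X(j\Delta)$ is the tensor product of $L_E(j\Delta_1)$ and $L_{E'}(j\Delta_2)$, so we can compute a basis of it for $j=1$ and $j=J$. Write $\tau_g$ for translation by $g$. For $i=1,2$, the divisor $\tau_{g_i}^*\Delta-\Delta$ is principal. It is the divisor of a computable product $b_i$ of a function on $E$ and a function on $E'$, both over $\FF_q$. The operator $U_if=b_i\cdot(f\circ\tau_{g_i})$ on $L_X(\Delta)$ satisfies
\[
\divi(U_if)+\Delta=\tau_{g_i}^*(\divi f+\Delta)\,.
\]
Hence $\divi f+\Delta$ is $G$-invariant, or equivalently a pullback from $A$, exactly when $f$ is a common eigenvector of $U_1$ and $U_2$. Every divisor over $\FF_q$ of bidegree $(\ell a,\ell)$ is linearly equivalent to one of the divisors $\Delta$. By the construction above, a search over $(Y,Y')$ and over all pairs of eigenvalues in $\FF_q$ therefore finds a common eigenvector $f_0$ over $\FF_q$. We define $\Theta$ by $\pi^*\Theta=\divi f_0+\Delta$.

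Functions on $A$ are the $G$-invariant functions on $X$. Dividing the common eigenspace that contains $f_0$ by $f_0$ gives $L(\Theta)$, and hence a basis $1,x_0,\dotsc,x_{n-1}$. Since $p\nmid|G|$, the space $L(J\Theta)$ is spanned by the sums $\sum_{g\in G}(f/f_0^J)\circ\tau_g$, where $f$ runs over a basis of $L_X(J\Delta)$.

It remains to list the points. For $W\in X(K)$, the point $\pi(W)$ is rational if and only if $W^\sigma-W\in G$. In that case $\ell W\in X(\FF_q)$ and $W\in X(\FF_{q^\ell})$. We compute all $\ell$-division points over $\FF_{q^\ell}$ of the rational points of $E$ and $E'$, by root finding. Among the resulting pairs $W$, we keep one from each $G$-orbit with $W^\sigma-W\in G$. Using a local equation of $\Delta$, formed from uniformizers on $E$ and $E'$, we test whether $W$ lies on $\pi^*\Theta$. If it does not, we evaluate the above functions at $W$ in the same way. This proves the third property and completes the proof of Theorem~\ref{thm:surface}.

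\end{document}
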